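\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[top=1.3in, bottom=1.3in, left=1.2in, right=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\fff}{\mathbb{F}}
\newcommand{\qqq}{\mathbb{Q}}
\newcommand{\ccc}{\mathbb{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}[1]{\langle #1\rangle}
\newcommand{\dg}{\trianglerighteq}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Lower bounds for the rigidity of Kronecker products\\ and group circulants}
\author{Claude}
\date{Autonomous unpublished manuscript}

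\begin{document}
\maketitle

\begin{abstract}
A matrix is \emph{rigid} if many of its entries must be altered before its rank becomes small. Since 2017, the Walsh--Hadamard matrices, Kronecker products of small matrices, and circulants of abelian groups have all been shown not to be rigid in the sense of Valiant. We prove lower bounds for matrices of these kinds in terms of the exponent $\omega$ of matrix multiplication. With the recently announced value $\omega=9/4$, they read as follows over $\ccc$.

First, for every fixed $0<a<1$ and target rank $r=n^a$, the $n\times n$ Walsh--Hadamard matrix has rigidity $n^{2+\Omega(1)}/r$. Earlier bounds for explicit matrices were $n^{2+o(1)}/r$. Second, the Kronecker product of two generic $\sqrt n\times\sqrt n$ matrices is Valiant-rigid: it takes $\Omega(n^{7/6})$ changes to bring its rank down to $n/10$. We show that Valiant-rigidity of this product is in fact equivalent to $\omega>2$.

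As an application, we determine the finite groups $G$ whose generic $G$-circulant matrix is Valiant-rigid. They are exactly the groups that have an irreducible representation of degree $|G|^{\Omega(1)}$. This confirms, for generic entries, the proposal of Dvir and Liu that highly non-abelian groups yield rigid matrices.
\end{abstract}

\section{Introduction}

\subsection{Known bounds on rigidity}

Valiant~\cite{valiant} showed that a linear map with circuits of linear size and logarithmic depth is the sum of a sparse matrix and a matrix of small rank. He asked for explicit matrices that have no such decomposition. We refer to~\cite{lokam} for the history of this problem and its other applications.

\begin{definition}
Let $M$ be a matrix over a field $\fff$. Its \emph{rigidity} $R_\fff(M,r)$ is the least number of non-zero entries in a matrix $Z$ over $\fff$ with $\rank(M-Z)\le r$. Its \emph{row-column rigidity} $R^{rc}_\fff(M,r)$ is the least $t$ such that $Z$ can be chosen with at most $t$ non-zero entries in each row and each column. A sequence of $n\times n$ matrices $M$, with $n\to\infty$, is \emph{Valiant-rigid} if for some $\eps>0$ it eventually satisfies $R_\fff(M,n/\log\log n)\ge n^{1+\eps}$.
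\end{definition}

Many structured matrices turned out not to be Valiant-rigid. Alman and Williams~\cite{alman-williams} proved this for the Walsh--Hadamard matrices, Dvir and Liu~\cite{dvir-liu} for the circulants of all abelian groups, and Alman~\cite{alman} for Kronecker products of matrices of a fixed order. Kivva strengthened the last result as follows.

\begin{theorem}[Kivva~\cite{kivva}]\label{thm:kivva}
For $d\ge2$ and $0<\eps<1$ there is $\gamma=\Omega\bigl(\eps^2/(d^{3/2}\log d\,\log^2(d/\eps))\bigr)$ with the following property. If $M$ has order $n\ge d^{1/\gamma}$ and is a Kronecker product of square matrices of order at most $d$, then $R^{rc}_\fff(M,n^{1-\gamma})\le n^\eps$.
\end{theorem}

Much less is known about lower bounds. Hadamard matrices have rigidity $\Omega(n^2/r)$~\cite{kashin-razborov}, and for a long time the best bound for any explicit matrix was $\Omega((n^2/r)\log(n/r))$~\cite{friedman,sss}. Recently Tomar~\cite{tomar} obtained the bound $(n^2/r)\,2^{\Omega(\sqrt{\log r})}$ for Kronecker products of invertible $2\times2$ matrices without zero entries, assuming a theorem of the preprint~\cite{oai-flat}. All of these bounds are $n^{2+o(1)}/r$. Stronger results are known for polylogarithmic target rank~\cite{alman26} and for random Toeplitz matrices~\cite{goldreich-tal}, although the latter are not Valiant-rigid either~\cite{dvir-liu}.

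Thus three questions remain. Is $n^2/r$ essentially the true rigidity of the Walsh--Hadamard matrix at some polynomial target rank? Can a Kronecker product of two matrices of equal order be Valiant-rigid? Can the circulant of a non-abelian group be Valiant-rigid?

\subsection{Our results: lower bounds from matrix multiplication}

Let $\omega$ be the exponent of matrix multiplication over the field under consideration, and put
\[ \mu=3-\frac6\omega. \]
So $\mu>0$ exactly when $\omega>2$, and $\mu=1/3$ when $\omega=9/4$. The value $9/4$ was announced in~\cite{oai-equal}; we discuss its role in Section~\ref{sec:exponent}. Our first result concerns fully explicit matrices.

\begin{theorem}\label{thm:explicit}
Let $\fff$ be a field and let $0<\nu<\mu/2$. There is $c>0$ such that the following holds. Let $M_1,\dots,M_K\in\fff^{2\times2}$ be invertible matrices without zero entries, let $M=\bigotimes_{i=1}^KM_i$, and let $n=2^K$. Then for all $1\le r\le n/36$,
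\[ R_\fff(M,r)\ \ge\ c\cdot\frac{n^2}{r}\cdot\min\left\{r^{\nu},\ \Bigl(\frac nr\Bigr)^{c}\right\}. \]
\end{theorem}

For $\omega=9/4$ the Walsh--Hadamard matrix therefore has rigidity $n^{3/2+\Omega(1)}$ at rank $\sqrt n$. For every $\eta>0$ it has rigidity $\Omega(n^2/r^{5/6+\eta})$ as long as $r$ is at most a sufficiently small power of $n$. To our knowledge, this is the first improvement on $n^2/r$ by a polynomial factor for an explicit matrix.

By Theorem~\ref{thm:kivva}, these matrices are not Valiant-rigid. The situation changes when the factors are large. We call a complex matrix, or a tuple of matrices, \emph{generic} if its entries are algebraically independent over $\qqq$, or over a larger field if one is specified.

\begin{theorem}\label{thm:two}
Let $B\in\ccc^{m\times m}$ be invertible, let $A\in\ccc^{d\times d}$ be generic over the field generated by the entries of $B$, and let $n=dm$. Then
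\[ R_\ccc(A\otimes B,\ n/10)\ \ge\ \frac{1}{27}\,d\,n^{2-3/\omega}. \]
\end{theorem}

For $\omega=9/4$ the bound is $dn^{2/3}/27$, which is $n^{7/6}/27$ for factors of equal order. It gives Valiant-rigidity whenever $d\ge n^{1/3+\eta}$ for a fixed $\eta>0$. In particular, the matrices $A\otimes I$ form an explicit linear space of dimension about $n^{2/3+2\eta}$ whose generic member is Valiant-rigid. Counting parameters requires dimension $n^{1+\Omega(1)}$, and we know of no earlier explicit example of dimension $O(n)$.

We complement Theorem~\ref{thm:two} with an upper bound. It shows that a large factor is necessary, and it removes the dependence of $\gamma$ on $d$ from Theorem~\ref{thm:kivva}.

\begin{theorem}\label{thm:upper}
For every $0<\eps<1$ there are $\gamma>0$ and $n_0$, depending only on $\eps$, such that the following holds over every field. If $M$ has order $n\ge n_0$ and is a Kronecker product of square matrices of order at most $d$, then $R^{rc}_\fff(M,n^{1-\gamma})\le d\,n^{\eps}$.
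\end{theorem}

\subsection{The exponent}\label{sec:exponent}

A preprint of OpenAI~\cite{oai-upper} proves that $\omega\le9/4$ over $\ccc$, and a second one~\cite{oai-equal} announces that the exponent equals $9/4$. We have not verified the latter, and none of our proofs uses it. Our theorems hold whatever the value of $\omega$ is. Their qualitative consequences need only $\omega>2$, and the numerical exponents that we quote need $\omega\ge9/4$ over $\ccc$.

In Theorem~\ref{thm:two} a lower bound on $\omega$ cannot be avoided. Let $\omega(a,b,c)$ be the exponent of multiplying a $d^a\times d^b$ matrix by a $d^b\times d^c$ matrix. One always has $\omega(k-1,1,1)\ge k$.

\begin{theorem}\label{thm:iff}
For every integer $k\ge2$ the following are equivalent over $\ccc$, where $d\to\infty$.
\begin{enumerate}[(i)]
\item $\omega(k-1,1,1)>k$.
\item The Kronecker product of a generic $k$-tuple of $d\times d$ matrices is Valiant-rigid.
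\item Some sequence of Kronecker products of $k$ matrices of order $d$ is Valiant-rigid.
\end{enumerate}
\end{theorem}

For $k=2$, condition (i) says that $\omega>2$.

\subsection{Application of our results: circulants of non-abelian groups}

Let $G$ be a group of order $n$ and let $f:G\to\ccc$. The \emph{$G$-circulant} $M_f$ has entries $f(gh^{-1})$ for $g,h\in G$. We call it generic if the $n$ values of $f$ are algebraically independent. After ruling out the abelian groups, Dvir and Liu~\cite{dvir-liu} proposed the circulants of highly non-abelian groups, such as $\mathrm{SL}_2(p)$, as new candidates for rigidity.

Let $d_\rho$ denote the degree of an irreducible complex representation $\rho$ of $G$, so that $\sum_\rho d_\rho^2=n$. Let $b(G)$ be the largest degree. The \emph{median degree} $d_G$ is the largest $d$ with $\sum_{d_\rho\ge d}d_\rho^2\ge n/2$.

\begin{theorem}\label{thm:groups}
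Let $G$ be a group of order $n$ and let $0<s<n\,d_G^{\,\mu}/250$.
\begin{enumerate}[(a)]
\item A generic $G$-circulant satisfies $R_\ccc(M_f,n/100)>s$.
\item Suppose also that $s\ge n$, and let $Q\ge n^{500s/n}$ be an integer. If the values of $f$ are independent and uniform in $\{1,\dots,Q\}$, then the same inequality holds with probability at least $1-n^{-s}$.
\end{enumerate}
\end{theorem}

For $\mathrm{SL}_2(p)$ we have $d_G\ge(p-1)/2$. The symmetric groups have only $n^{o(1)}$ irreducible representations, so for them $d_G=n^{1/2-o(1)}$. For $\omega=9/4$ we get rigidity $\Omega(n^{10/9})$ and $n^{7/6-o(1)}$, respectively. In general we obtain a complete classification.

\begin{corollary}\label{cor:groups}
Assume that $\omega>2$ over $\ccc$. For a sequence of finite groups $G$ of increasing order, the generic $G$-circulants are Valiant-rigid over $\ccc$ if and only if $b(G)\ge|G|^{\Omega(1)}$.
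\end{corollary}

\begin{remark}
We do not construct explicit Valiant-rigid matrices. In Theorem~\ref{thm:groups}(b), random entries with $n^\eta$ bits suffice for Valiant-rigidity, for any fixed $\eta>0$. Our method does not reach random $0/1$ entries.
\end{remark}

\subsection{Our approach}

By Strassen's duality~\cite{strassen}, the value of $\omega$ is witnessed by a measure on tensors called a spectral point. From a decomposition of a matrix into a low-rank part and a sparse part we derive a tensor whose measure is both small and large. To do so, we attach a tensor to the matrix and restrict it to the kernel of the low-rank part. The sparse part then bounds its measure from above. For the lower bound we show that the restricted tensor still contains large matrix multiplications.

The main task is to find matrix multiplication in a single matrix. For Theorem~\ref{thm:explicit} we select a tall submatrix and regard it as a family of commuting diagonal matrices. A commutator with one fixed matrix turns this family into many copies of a matrix of indeterminates. For Theorems~\ref{thm:two} and~\ref{thm:groups} we differentiate the decomposition with respect to the generic entries. This produces one pair of kernels and one sparsity pattern that serve a whole linear space of matrices.

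Several ingredients come from earlier work. Spectral points, and the tensor of a list of linear forms, are applied to rigidity in~\cite{tomar}, following preprints of OpenAI. Lemma~\ref{lem:separate} is the separation argument of~\cite{oai-upper}. The use of Borel-fixed subspaces follows Landsberg and Micha{\l}ek~\cite{landsberg-michalek}, and the varieties of non-rigid matrices were studied in~\cite{ghil}. Our upper bounds combine the deletion of atypical rows and columns from~\cite{alman,kivva} with Bene\v s networks~\cite{benes}.

Section~\ref{sec:tensors} reviews spectral points, and Section~\ref{sec:holes} treats matrix multiplication on subspaces. We prove Theorem~\ref{thm:explicit} in Section~\ref{sec:explicit} and Theorem~\ref{thm:two} in Section~\ref{sec:generic}. The upper bounds are in Section~\ref{sec:upper} and the results on groups are in Section~\ref{sec:groups}.

\subsection{Notation}

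We write $[n]=\{1,\dots,n\}$, and logarithms are binary. The matrix unit with a $1$ in position $(i,j)$ is $E_{ij}$, and $X\circ Y$ is the entrywise product. Extending the field does not increase rigidity and does not change $\omega$ (see~\cite[Ch.~15]{bcs}). So in Sections~\ref{sec:tensors}--\ref{sec:explicit} we assume that $\fff$ is algebraically closed. Closures are taken in the Zariski topology.

\section{Spectral points}\label{sec:tensors}

A \emph{tensor} is a trilinear form $T(x,y,z)$ on three finite-dimensional spaces. A \emph{restriction} of $T$ is obtained by a linear substitution in each argument. We write $T\dg T'$, and call $T'$ a \emph{degeneration} of $T$, if $T'$ lies in the closure of the set of restrictions of $T$. This relation is transitive. The matrix multiplication tensor is
\[ \mm{a,b,c}(X,Y,Z)=\operatorname{tr}(XYZ),\qquad X\in\fff^{a\times b},\quad Y\in\fff^{b\times c},\quad Z\in\fff^{c\times a}. \]
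In particular, $\mm{1,1,c}=x\sum_{u\in[c]}y_uz_u$.

A \emph{spectral point} is a map $\Phi$ from tensors to non-negative reals that is additive under direct sums, multiplicative under tensor products, monotone under degeneration, and satisfies $\Phi(\mm{1,1,1})=1$.

\begin{theorem}[Strassen~\cite{strassen}]\label{thm:strassen}
Every spectral point $\Phi$ has exponents $\theta_1,\theta_2,\theta_3\in[0,1]$ such that $\Phi(\mm{a,b,c})=a^{\theta_1}b^{\theta_2}c^{\theta_3}$ for all positive integers $a,b,c$. Moreover, $\omega(a,b,c)$ is the maximum of $a\theta_1+b\theta_2+c\theta_3$ over all spectral points.
\end{theorem}

Rotating the three arguments of tensors turns a spectral point into another one and shifts its exponents cyclically. By \emph{the three extremal points} we mean a fixed spectral point with $\theta_1+\theta_2+\theta_3=\omega$ and its two rotations. For each $i$, the values of $\theta_i$ at these three points add up to $\omega$.

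In the next two lemmas $\Phi$ is any spectral point. The first is the only place where the lower bounds use sparsity.

\begin{lemma}\label{lem:sparse}
Let $T=\sum_{i=1}^n\ell_i(x)B_i(y,z)$, where the $\ell_i$ are linear forms and the $B_i$ are bilinear forms. If $\sum_i\rank(B_i)\le s$ and $s>0$, then $\Phi(T)\le n(s/n)^{\theta_3}$.
\end{lemma}
\begin{proof}
Put $s_i=\rank(B_i)$. Then $T$ is a restriction of $\bigoplus_{s_i>0}\mm{1,1,s_i}$, so $\Phi(T)\le\sum_{s_i>0}s_i^{\theta_3}$. The claim follows by concavity.
\end{proof}

The second lemma is a form of the shared-leg inequality of~\cite{oai-upper}. We include the proof for completeness.

\begin{lemma}\label{lem:separate}
Let $T=\sum_{a=1}^hT_a(x,y_a,z_a)$, where $y_1,\dots,y_h$ and $z_1,\dots,z_h$ are disjoint blocks of variables. Then $\Phi(T)\ge\frac13h^{\theta_3}\min_a\Phi(T_a)$.
\end{lemma}
\begin{proof}
Choose $L\in\{3h-1,3h\}$ that is non-zero in $\fff$, and a primitive $L$-th root of unity $\zeta$. Take the direct sum of $L$ copies of $T$. In the $i$-th copy substitute
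\[ x\mapsto\sum_{g\in[h]}\zeta^{2ig}x_g,\qquad y_a\mapsto\sum_{u\in[h]}\zeta^{i(u-a)}y_{a,u},\qquad z_a\mapsto\sum_{v\in[h]}\zeta^{-i(v+a)}z_{a,v}, \]
where $x_g,y_{a,u},z_{a,v}$ are new blocks of variables. Since $|2(g-a)+u-v|<L$, the result is $L$ times the sum of those terms $T_a(x_g,y_{a,u},z_{a,v})$ for which $u-v=2(a-g)$.

Now multiply $x_g$ by $t^{g^2}$, $y_{a,u}$ by $t^{au-a^2}$, and $z_{a,v}$ by $t^{-av}$. Each of these terms is multiplied by $t^{(g-a)^2}$. At $t=0$ only the terms with $g=a$ and $u=v$ remain, and they form $\bigoplus_aT_a\otimes\mm{1,1,h}$. Hence $3h\,\Phi(T)\ge h^{\theta_3}\sum_a\Phi(T_a)$.
\end{proof}

\section{Matrix multiplication on subspaces}\label{sec:holes}

We remove the low-rank part of a decomposition by passing to its kernel, over which we have no control. The following lemma shows that matrix multiplication survives on any subspaces of small codimension.

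\begin{lemma}\label{lem:holes}
Let $T=\bigoplus_\rho\mm{a_\rho,b_\rho,c_\rho}$. Let $T'$ be the restriction of $T$ to subspaces $V_1,V_2,V_3$ of its three spaces, of codimensions at most $q_1,q_2,q_3$. Then there are sets of indices $\calB_1,\calB_2,\calB_3$ with
\[ \sum_{\rho\in\calB_1}a_\rho b_\rho\le9q_1,\qquad\sum_{\rho\in\calB_2}b_\rho c_\rho\le9q_2,\qquad\sum_{\rho\in\calB_3}c_\rho a_\rho\le9q_3, \]
such that
\[ T'\ \dg\bigoplus_{\rho\notin\calB_1\cup\calB_2\cup\calB_3}\mm{\lceil a_\rho/3\rceil,\lceil b_\rho/3\rceil,\lceil c_\rho/3\rceil}. \]
\end{lemma}
\begin{proof}
The form $T$ is invariant under the substitutions
\[ (X_\rho,Y_\rho,Z_\rho)\mapsto(P_\rho X_\rho Q_\rho^{-1},\ Q_\rho Y_\rho S_\rho^{-1},\ S_\rho Z_\rho P_\rho^{-1}), \]
where all $P_\rho,Q_\rho,S_\rho$ are invertible and upper triangular. These tuples form a connected solvable group, which acts on the product of three Grassmannians containing $(V_1,V_2,V_3)$. By Borel's fixed point theorem~\cite[Theorem~10.4]{borel}, a connected solvable group acting on a non-empty projective variety has a fixed point. So the closure of the orbit of $(V_1,V_2,V_3)$ contains a fixed triple $(W_1,W_2,W_3)$.

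In a neighborhood of this triple, choose bases of the three subspaces that depend regularly on the point. The coefficients of $T$ in these bases are regular functions, and on the orbit they describe tensors isomorphic to $T'$. Therefore the restriction of $T$ to $W_1,W_2,W_3$ is a degeneration of $T'$.

The invertible upper triangular tuples span the space of all upper triangular tuples. So $W_1$ is closed under left and right multiplication by the upper triangular matrix units of each summand. It follows that $W_1$ is spanned by matrix units $E^\rho_{ij}$. It also follows that if $E^\rho_{ij}\notin W_1$, then $E^\rho_{i'j'}\notin W_1$ for all $i'\ge i$ and $j'\le j$, since $E_{ij}=E_{ii'}E_{i'j'}E_{j'j}$.

Let $J(a)=\{i\in[a]:\min(i,a+1-i)\ge a/3\}$. This set has $a-2(\lceil a/3\rceil-1)\ge\lceil a/3\rceil$ elements. Put $\rho$ in $\calB_1$ if $E^\rho_{ij}\notin W_1$ for some $i\in J(a_\rho)$ and $j\in J(b_\rho)$. In that case $W_1$ omits at least $(a_\rho+1-i)j\ge a_\rho b_\rho/9$ matrix units of this summand. This gives the bound on $\calB_1$. Define $\calB_2$ and $\calB_3$ from $W_2$ and $W_3$ in the same way. Finally, keep only the summands outside these three sets, and in each of them keep only the indices in $J(a_\rho)$, $J(b_\rho)$ and $J(c_\rho)$.
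\end{proof}

\section{Rigidity of Kronecker products of $2\times2$ matrices}\label{sec:explicit}

In this section we view a tensor as a matrix $T(x)$ of linear forms in $x$, through the form $y^TT(x)z$. Thus $T(x)\otimes I_c$ is the tensor $T\otimes\mm{1,1,c}$, and a $d\times d$ matrix of distinct variables is isomorphic to $\mm{d,d,1}$.

Write $T\dg_xT'$ if $T'(x)$ lies in the closure of the set of products $P\,T(x)\,Q$ with constant matrices $P,Q$. This is a degeneration that leaves $x$ untouched. It is transitive, it is compatible with tensor products, and it remains valid when $x$ is restricted to a subspace.

\subsection{Matrix multiplication from a commutator}

\begin{definition}
A \emph{cube matrix} is a $2^m\times m$ matrix $W$, with rows indexed by $w\in\{0,1\}^m$, whose entries have the form $W_{w,p}=\lambda_p(w_p)$, where $\lambda_p(0)\ne\lambda_p(1)$ for every $p$.
\end{definition}

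The basic example is the matrix whose rows are all the vectors in $\{\pm1\}^m$.

\begin{lemma}\label{lem:commutator}
Let $W$ be a cube matrix with $m=d^2$ columns, indexed by $[d]\times[d]$. Regard $x\in\fff^m$ as a $d\times d$ matrix $X$. Then there are $d\times d$ matrices $\sigma_w$ with entries $\pm1$ such that
\[ \diag(Wx)\otimes I_{2d}\ \dg_x\ \diag\bigl(\sigma_w\circ X:\ w\in\{0,1\}^m\bigr), \]
where the right-hand side is a block-diagonal matrix.
\end{lemma}
\begin{proof}
Let $\Lambda_p$, $S_p$ and $C_p$ act on the $p$-th factor of $(\fff^2)^{\otimes m}$ by
\[ \begin{pmatrix}\lambda_p(0)&0\\0&\lambda_p(1)\end{pmatrix},\qquad\frac1{\lambda_p(0)-\lambda_p(1)}\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}, \]
respectively, and as the identity on the other factors. Then $\diag(Wx)=\sum_px_p\Lambda_p$. We have $\Lambda_pS_p-S_p\Lambda_p=C_p$, while $\Lambda_p$ commutes with $S_{p'}$ for $p'\ne p$.

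Put $\Lambda=\diag(Wx)\otimes I_d$ and $S=\sum_pS_p\otimes E_p$, where $E_p$ is the $d\times d$ matrix unit at position $p$. Then
\[ \begin{pmatrix}I&-S\end{pmatrix}\begin{pmatrix}\Lambda&0\\0&\Lambda\end{pmatrix}\begin{pmatrix}S\\I\end{pmatrix}=\Lambda S-S\Lambda=\sum_px_p\,C_p\otimes E_p. \]
The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ is similar to a triangular matrix with diagonal $(1,-1)$. So in every characteristic $\diag(1,-1)$ lies in the closure of its conjugacy class. Conjugating each factor $\fff^2$ separately, we may replace every $C_p$ by $\diag(1,-1)$ acting on the $p$-th factor. The result is the required block-diagonal matrix, with $(\sigma_w)_p=(-1)^{w_p}$.
\end{proof}

\subsection{A lower bound for tall matrices}

\begin{theorem}\label{thm:tall}
Let $W_1,\dots,W_k$ be cube matrices with $d^2$ columns each, let $B$ be an invertible square matrix, and let $\mathbf 1$ be an all-ones column. Suppose that $U=W_1\otimes\dots\otimes W_k\otimes B\otimes\mathbf 1$ has $n$ rows and $q$ columns. Then
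\[ R_\fff(U,q/18)\ \ge\ \frac n{133}\left(\frac{d^{\,\mu}}2\right)^k. \]
\end{theorem}
\begin{proof}
Let $e$ be the order of $B$, and put $D=d^k$ and $h=n/e$. Then $q=eD^2$. Suppose that $\rank(U-Z)\le q/18$ and that $Z$ has at most $s$ non-zero entries, where $s>0$. Let $V=\ker(U-Z)$, and let $T$ be the tensor $\diag(Ux)$ with $x$ restricted to $V$. On $V$ we have $Ux=Zx$, so
\[ T(x,y,z)=\sum_{i=1}^qx_i\sum_wZ_{w,i}\,y_wz_w. \]
By Lemma~\ref{lem:sparse}, every spectral point satisfies
\begin{equation}\label{eq:tall-upper}
\Phi(T)\le q(s/q)^{\theta_3}.
\end{equation}

For the lower bound, regard $(I\otimes B)x$ as a tuple of $e$ matrices $X_1,\dots,X_e$ of order $D$. This is an invertible change of variables. Take the tensor product of the degenerations that Lemma~\ref{lem:commutator} gives for $W_1,\dots,W_k$. The factor $\mathbf 1$ only repeats the blocks, so we obtain
\[ \diag(Ux)\otimes I_{2^kD}\ \dg_x\ \diag\bigl(\sigma_a\circ X_t:\ a\in[h],\ t\in[e]\bigr) \]
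for some $D\times D$ matrices $\sigma_a$ with entries $\pm1$.

Let $T_a$ be the tensor $\diag(\sigma_a\circ X_t:t\in[e])$ with $x$ restricted to $V$. After changing the signs of variables, $T_a$ is the direct sum of $e$ copies of $\mm{D,D,1}$ with its first argument restricted to a subspace of codimension at most $eD^2/18$. Lemma~\ref{lem:holes} discards at most $e/2$ of the summands. Hence $\Phi(T_a)\ge\frac e2(D/3)^{\theta_1+\theta_2}$. Lemma~\ref{lem:separate} and Eq.~\eqref{eq:tall-upper} now give
\[ q\,(s/q)^{\theta_3}\,(2^kD)^{\theta_3}\ \ge\ \frac e6\,h^{\theta_3}\,(D/3)^{\theta_1+\theta_2}. \]
Multiply these inequalities for the three extremal points and take the $\omega$-th root. Since $q/e=D^2$, we get
\[ \frac sq\cdot2^kD\ \ge\ (6D^2)^{-3/\omega}\cdot\frac{hD^2}9. \]
Finally, $qh=nD^2$ and $9\cdot6^{3/\omega}\le9\cdot6^{3/2}<133$. Therefore $s\ge nD^{3-6/\omega}2^{-k}/133$.
\end{proof}

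\begin{remark}
Work over $\ccc$, omit the factors $B$ and $\mathbf 1$, and let $d$ be a large constant. For every $\nu<\mu/2$ we obtain $q^{O(1)}$ explicit vectors in $\{\pm1\}^q$ whose average Hamming distance from any subspace of dimension at most $q/18$ is $\Omega(q^\nu)$. This is a \emph{rigid set} of the kind studied in~\cite{apy}; see also~\cite{volk}.
\end{remark}

\subsection{From tall matrices to square matrices}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Fix a power of two $d$ so large that $m=d^2$ satisfies $d^{\,\mu}/2\ge m^\nu$. Let $q$ be the power of two with $18r\le q<36r$, so that $q\le n$. Put
\[ k=\left\lfloor\min\left\{\frac{\log q}{\log m},\ \frac{\log(n/q)}m\right\}\right\rfloor,\qquad j=\log q-k\log m,\qquad l=K-mk-j. \]
All three numbers are non-negative integers.

Index the rows and columns of $M$ by $\fff_2^K$. Split the $K$ coordinates into $k$ groups of size $m$, one group $J$ of size $j$, and one group of size $l$. Let $C$ be the set of strings that have exactly one $1$ in each of the first $k$ groups, are arbitrary on $J$, and vanish on the last group. Then $|C|=m^k2^j=q$.

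For $v\in\fff_2^K$ consider the submatrix of $M$ formed by the columns in $v+C$. Divide its row $w$ by $\prod_{i\notin J}M_i(w_i,v_i)$; this does not affect rigidity. The result has the form required in Theorem~\ref{thm:tall}, with $B=\bigotimes_{i\in J}M_i$ and
\[ \lambda_i(a)=M_i(a,v_i+1)/M_i(a,v_i). \]
Here $\lambda_i(0)\ne\lambda_i(1)$ because $\det M_i\ne0$.

Suppose that $\rank(M-Z)\le r$. By Theorem~\ref{thm:tall}, for every $v$ the matrix $Z$ has at least $nm^{\nu k}/133$ non-zero entries in the columns $v+C$. There are $n$ choices of $v$, and each column is used by $q$ of them. Hence
\[ R_\fff(M,r)\ \ge\ \frac{n^2}{133\,q}\,m^{\nu k}\ \ge\ \frac{n^2}{133\,q\,m^\nu}\,\min\left\{q^\nu,\ (n/q)^{\nu(\log m)/m}\right\}. \]
Since $m$ is a constant and $r\le q<36r$, the theorem follows.
\end{proof}

\section{Rigidity of Kronecker products with a large factor}\label{sec:generic}

In this section $\fff=\ccc$. Let $\calM\subseteq\ccc^{n\times n}$ be a linear space. Its \emph{tensor} is the form $T_\calM(x,M,y)=x^TMy$ on $\ccc^n\times\calM\times\ccc^n$. Put
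\[ \calM(r,s)=\{M\in\calM:\ R_\ccc(M,r)\le s\}. \]
For a set $\Gamma$ of positions let $\ccc^\Gamma$ be the space of matrices supported in $\Gamma$, and let
\begin{equation}\label{eq:Y}
Y_\Gamma=\{(M,Z)\in\calM\times\ccc^\Gamma:\ \rank(M-Z)\le r\}.
\end{equation}
Then $\calM(r,s)$ is the union of the projections of the sets $Y_\Gamma$ with $|\Gamma|\le s$. So it is constructible, and it is defined over any field over which $\calM$ is defined. If it contains a point that is generic over such a field, then it is dense in $\calM$.

\begin{lemma}\label{lem:tangent}
Let $s>0$, and suppose that $\calM(r,s)$ has codimension at most $q$ in $\calM$. Then there are subspaces of $\ccc^n$, $\calM$, $\ccc^n$, of codimensions at most $r$, $q$, $r$, such that the restriction $T'$ of $T_\calM$ to them satisfies $\Phi(T')\le n(s/n)^{\theta_3}$ for every spectral point $\Phi$.
\end{lemma}
\begin{proof}
Split the sets $Y_\Gamma$ according to the exact rank of $M-Z$, and then into irreducible components. There are finitely many pieces, so one of them, $Y$, projects onto a set of codimension at most $q$ in $\calM$. Let $\Gamma$ and $r'\le r$ be its pattern and its rank.

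In characteristic zero, the differential of a morphism at a general point has rank equal to the dimension of the image. So there is a smooth point $(M_0,Z_0)$ of $Y$ whose tangent space projects onto a subspace $V_2\subseteq\calM$ of codimension at most $q$. Choose a linear map $Z:V_2\to\ccc^\Gamma$ such that $(M,Z(M))$ is a tangent vector for every $M\in V_2$.

Let $V_1$ and $V_3$ be the left and right kernels of $L_0=M_0-Z_0$. The tangent space at $L_0$ to the manifold of matrices of rank $r'$ consists of the matrices $L$ with $x^TLy=0$ for all $x\in V_1$ and $y\in V_3$. The difference map sends $Y$ into this manifold, so $M-Z(M)$ lies in this tangent space for all $M\in V_2$. Thus on $V_1\times V_2\times V_3$ we have
\[ x^TMy=\sum_{i=1}^nx_i\sum_{j:\,(i,j)\in\Gamma}Z(M)_{ij}\,y_j. \]
The inner sums are bilinear forms in $(M,y)$ whose ranks add up to at most $|\Gamma|\le s$. Now apply Lemma~\ref{lem:sparse}.
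\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\calM=\{A'\otimes B:A'\in\ccc^{d\times d}\}$. Regard $x,y\in\ccc^n$ as $d\times m$ matrices $X,Y$. Then
\[ x^T(A'\otimes B)y=\operatorname{tr}\bigl((XB)^TA'Y\bigr). \]
Since $B$ is invertible, $T_\calM$ is isomorphic to $\mm{m,d,d}$.

Let $s=R_\ccc(A\otimes B,n/10)$. This is positive because $A\otimes B$ is invertible. As $A$ is generic, $\calM(n/10,s)$ is dense, so Lemma~\ref{lem:tangent} applies with $q=0$. In Lemma~\ref{lem:holes} the single summand cannot be discarded, since $9n/10<md$. Hence every spectral point satisfies
\begin{equation}\label{eq:two}
(m/3)^{\theta_1}(d/3)^{\theta_2+\theta_3}\le n(s/n)^{\theta_3}.
\end{equation}
The product over the three extremal points is $(md^2/27)^\omega\le n^3(s/n)^\omega$. Since $md^2=nd$, this is the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}, (i)$\Rightarrow$(ii)$\Rightarrow$(iii)]
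Let $A$ be the first factor and let $B$ be the Kronecker product of the others, so that $m=d^{k-1}$ and $n=d^k$. Apply Eq.~\eqref{eq:two} to a spectral point with $(k-1)\theta_1+\theta_2+\theta_3=\omega(k-1,1,1)$. We get $n^{\omega(k-1,1,1)/k}/27\le\max(n,s)$, so (i) implies (ii). Clearly (ii) implies (iii).
\end{proof}

\section{Upper bounds for Kronecker products}\label{sec:upper}

In this section $\fff$ is an arbitrary field.

\begin{definition}
A rectangular matrix is \emph{$q$-blocked} if the set of all its rows and columns can be partitioned into classes of size at most $q$, so that the row and the column of every non-zero entry lie in the same class.
\end{definition}

For example, if $A$ has order $d$, then $I\otimes A\otimes I$ is $2d$-blocked. The sparsity of a product of blocked matrices can be as large as the product of their sparsities. We show that after a change of small rank one pays for the block size only once.

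\begin{lemma}\label{lem:blocked}
For all $t\ge1$ and $0<\eps<1$ there are $0<\gamma<1$ and $N_0$ such that the following holds for $N\ge N_0$ and $q\ge1$. Let the square matrix $M$ be a product of at most $t$ matrices, each $q$-blocked and with at most $N$ rows and at most $N$ columns. Then $R^{rc}_\fff(M,N^{1-\gamma})\le qN^\eps$.
\end{lemma}
\begin{proof}
We may assume that $q<N$. Let $2^b$ be the least power of two that is at least $\max(q,N^{\eps/2})$, and let $2^K$ be the least power of two that is at least $6N$.

In each factor, merge classes as long as two of them have total size at most $2^b$. At most $4N/2^b+1$ classes remain. Pad every factor with zero rows and columns to order $2^K$. It then equals a block-diagonal matrix with blocks of order $2^b$, multiplied on both sides by permutation matrices. The product $M'$ of the padded factors contains $M$ as a submatrix, so it is enough to treat $M'$.

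Index rows and columns by $\{0,1\}^K$. Say that a matrix \emph{acts on} $I\subseteq[K]$ if its $(x,y)$ entry vanishes unless $x$ and $y$ agree outside $I$. We take the block-diagonal matrices above to act on $[b]$.

By K\H onig's edge-coloring theorem, every permutation of a product set $S\times S'$ is a product of three permutations, of which the first and the last change only the $S$-coordinate and the second changes only the $S'$-coordinate (see~\cite{benes}). By induction, every permutation matrix of order $2^K$ is a product of $2\lceil K/b\rceil-1=O(1/\eps)$ matrices, each acting on a set of at most $b$ coordinates.

A matrix acting on a set $I$ with $|I|\le b$ has the form $\Pi B\Pi$. Here $B$ acts on $[b]$, and $\Pi$ exchanges the coordinates in $I\setminus[b]$ with equally many coordinates in $[b]\setminus I$. Thus $M'$ is a product of matrices acting on $[b]$ and of at most $\tau$ such exchanges, where $\tau$ depends only on $t$ and $\eps$.

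The exchange of two bits fixes the strings $00$ and $11$, and acts on the span of $01$ and $10$ as
\[ \begin{pmatrix}0&1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}. \]
So an exchange of $j$ pairs of coordinates is the product of a diagonal matrix and three matrices of the form $F^{\otimes j}\otimes I$. Here $F$ is the $4\times4$ identity matrix with one more non-zero entry, in position $(01,10)$ or $(10,01)$.

Let $\dist(x,y)$ be the number of coordinates outside $[b]$ in which $x$ and $y$ differ. Consider one factor $F^{\otimes j}\otimes I$, and let $u(x)$ be the number of ones among the $j$ exchanged coordinates outside $[b]$. In a non-zero entry $(x,y)$ of this factor all changed pairs change in the same direction. Therefore $\dist(x,y)=|u(x)-u(y)|$.

Let $\delta>0$. By Hoeffding's inequality, at most $2^{K+1}\mathrm e^{-2\delta^2K}$ strings satisfy $|u(x)-j/2|>\delta K$. Replace the corresponding rows and columns of the factor by zeros. Its remaining non-zero entries satisfy $\dist(x,y)\le2\delta K$.

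Do this in all of the at most $3\tau$ such factors, and let $Z$ be the new product. Replacing the factors one at a time, we see that
\[ \rank(M'-Z)\le12\,\tau\,2^K\mathrm e^{-2\delta^2K}. \]
The matrices acting on $[b]$ contribute nothing to the distance, so every non-zero entry of $Z$ satisfies $\dist(x,y)\le6\tau\delta K$. Choose $\delta$ so small that $6\tau\delta<1/2$ and the binary entropy of $6\tau\delta$ is at most $\eps/4$. Then each row and each column of $Z$ has at most
\[ 2^b\cdot2^{\eps K/4}\le2qN^{\eps/2}(12N)^{\eps/4} \]
non-zero entries. For large $N$ this is at most $qN^\eps$, and the rank is at most $N^{1-\delta^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
As in~\cite{kivva}, pack the factors into as few groups as possible, so that the Kronecker product $A_j$ of each group has order at most $dn^{\eps/3}$. All but at most one of the $A_j$ have order greater than $n^{\eps/6}$, so there are at most $6/\eps+1$ groups. Up to a permutation of the indices, $M$ is the product of the matrices $I\otimes A_j\otimes I$, and these are $2dn^{\eps/3}$-blocked. Apply Lemma~\ref{lem:blocked} with $N=n$ and with $\eps/3$ in place of $\eps$.
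\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}, (iii)$\Rightarrow$(i)]
Assume that $\omega(k-1,1,1)=k$. Fix $0<\eps<1$, put $t=\lceil1/\eps\rceil$, and let $\gamma$ be given by Lemma~\ref{lem:blocked} for $\eps$ and $k(2t+1)$ factors. There is a constant $p\ge2$ such that $\mm{p^{k-1},p,p}$ has tensor rank $L$ with $p^k\le L\le p^{k(1+\gamma)}$. This means that there are fixed matrices $P,Q$ such that
\[ A\otimes I_{p^{k-1}}=P\,\Delta(A)\,Q\qquad\text{for all }A\in\ccc^{p\times p}, \]
where $\Delta(A)$ is a diagonal matrix of order $L$ that depends linearly on $A$. Take the Kronecker product of $e$ such identities and extend by linearity. For every $A$ of order $p^e$ we get $A\otimes I_{p^{(k-1)e}}=P^{\otimes e}\Delta\,Q^{\otimes e}$ with a diagonal matrix $\Delta$, up to a permutation of the indices.

Let $M$ be a Kronecker product of $k$ matrices of order $d$, and let $n=d^k$. Choose $e$ with $d\le p^e<pd$, and pad the factors with zeros to order $p^e$. Then $M$ is a submatrix of a product of $k$ matrices of the kind just described. Put $N=L^e\le(p^kn)^{1+\gamma}$.

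Split the $e$ Kronecker factors of $P^{\otimes e}$ and of $Q^{\otimes e}$ into $t$ groups of size at most $\lceil e/t\rceil$. This writes each of the two matrices as a product of $t$ matrices that are $2LN^{1/t}$-blocked and have at most $N$ rows and at most $N$ columns. By Lemma~\ref{lem:blocked}, the rank of $M$ can be reduced to $N^{1-\gamma}=O(n^{1-\gamma^2})$ with $2LN^{2\eps}=O(n^{4\eps})$ changes in each row. Since $\eps$ was arbitrary, (iii) fails.
\end{proof}

\section{Application to the rigidity of group circulants}\label{sec:groups}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $\calM$ be the space of $G$-circulants. For an irreducible representation $\rho$ put
\[ X_\rho=\frac{d_\rho}n\sum_gx_g\,\rho(g^{-1}),\qquad F_\rho=\sum_gf(g)\rho(g),\qquad Y_\rho=\sum_gy_g\,\rho(g). \]
These are invertible changes of variables in $x$, $f$ and $y$. By Fourier inversion, $x^TM_fy=\sum_\rho\operatorname{tr}(X_\rho F_\rho Y_\rho)$. So $T_\calM$ is isomorphic to $\bigoplus_\rho\mm{d_\rho,d_\rho,d_\rho}$.

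We claim that $\calM(n/100,s)$ has codimension greater than $n/100$. Suppose not, and apply Lemmas~\ref{lem:tangent} and~\ref{lem:holes}. The discarded summands satisfy $\sum d_\rho^2\le0.27n$. So the remaining summands with $d_\rho\ge d_G$ satisfy $\sum d_\rho^2\ge0.23n$. Summing over the latter, we get for each of the three extremal points
\[ n(s/n)^{\theta_3}\ \ge\ \sum(d_\rho/3)^\omega\ \ge\ 0.23\,n\,d_G^{\,\omega-2}\,3^{-\omega}. \]
The product of the three inequalities gives $s/n\ge0.23^{3/\omega}d_G^{\,\mu}/27>d_G^{\,\mu}/250$. This contradicts the choice of $s$. The claim follows, and so does part (a).

For (b), define the degree of a closed set as the sum of the degrees of its irreducible components. We use two standard facts~\cite{heintz,heintz-schnorr}. First, intersecting a closed set of dimension $e$ with any number of hypersurfaces of degree at most $D$ multiplies its degree by at most $D^e$. Second, passing to the closure of a linear image does not increase the degree.

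There are at most $n^{2s}$ patterns $\Gamma$ of size $\lfloor s\rfloor$. Each set $Y_\Gamma$ in Eq.~\eqref{eq:Y}, with $r=n/100$, is defined by minors of degree at most $n$ in at most $2s$ variables. So the closure of its projection has degree at most $n^{2s}$, and by the claim it has dimension less than $0.99n$. The grid $[Q]^n$ is an intersection of hypersurfaces of degree $Q$. Hence this closure contains at most $n^{2s}Q^{0.99n}$ points of the grid. The probability of failure is therefore at most $n^{4s}Q^{-n/100}\le n^{-s}$.
\end{proof}

To obtain the classification, we compare the median degree with the largest degree.

\begin{lemma}\label{lem:median}
Every finite group satisfies $d_G\ge\sqrt{b(G)}$.
\end{lemma}
\begin{proof}
Let $\rho$ be irreducible of degree $b=b(G)$. Let $V$ be the part of the regular representation formed by the irreducible representations $\sigma$ with $d_\sigma<\sqrt b$. If $\tau$ is a constituent of $\rho\otimes\sigma$ for such a $\sigma$, then $\rho$ is a constituent of $\tau\otimes\sigma^*$, and so $d_\tau\ge b/d_\sigma>\sqrt b$.

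The tensor product of $\rho$ with the regular representation is the sum of $b$ copies of the regular representation, and it contains $\rho\otimes V$. Hence $b\dim V\le b\sum_{d_\tau>\sqrt b}d_\tau^2\le b(n-\dim V)$. So $\dim V\le n/2$.
\end{proof}

The other direction rests on two known results.

\begin{theorem}[\cite{chmn}, {\cite[Theorem~12.26]{isaacs}}]\label{thm:abelian}
The Fitting subgroup of a finite group $G$ has index at most $b(G)^4$. A finite nilpotent group $H$ has an abelian subgroup of index at most $b(H)^4$. Consequently, $G$ has an abelian subgroup of index at most $b(G)^8$.
\end{theorem}

\begin{theorem}[Dvir, Liu~\cite{dvir-liu}]\label{thm:dft}
There are $c_1,c_2>0$ such that for every $0<\eps<1$ the character table $F$ of any abelian group of sufficiently large order $a$ satisfies $R^{rc}_\ccc\bigl(F,\ a/\exp(\eps^{c_1}(\log a)^{c_2})\bigr)\le a^\eps$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
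If $b(G)\ge n^{\Omega(1)}$, then Lemma~\ref{lem:median} and Theorem~\ref{thm:groups}(a) give Valiant-rigidity, because $\mu>0$.

Otherwise $b(G)=n^{o(1)}$ along a subsequence. By Theorem~\ref{thm:abelian}, these groups have abelian subgroups $H$ of index $k=n^{o(1)}$. Order the elements of $G$ by the cosets $gH$. Then every $G$-circulant is a $k\times k$ array of $H$-circulants. The character table $F$ of $H$ diagonalizes all $H$-circulants, so
\[ M_f=(I_k\otimes F^{-1})\,B\,(I_k\otimes F), \]
where $B$ has at most $k$ non-zero entries in each row and each column. The matrix $F^{-1}$ is a multiple of the conjugate transpose of $F$, so Theorem~\ref{thm:dft} applies to both.

Fix $0<\eps<1$, and replace $F$ and $F^{-1}$ by their sparse parts. This changes the product by a matrix of rank at most $2n/\exp(\eps^{c_1}(\log|H|)^{c_2})=o(n/\log\log n)$. The new product has at most $kn^{2\eps}$ non-zero entries in each row. Since $\eps$ was arbitrary, the sequence is not Valiant-rigid.
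\end{proof}

\end{document}
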